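\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathrm{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Zer}{Zer}
\DeclareMathOperator{\Reali}{Reali}
\DeclareMathOperator{\rdeg}{rdeg}

\begin{document}

\title{A short proof of the real Bezout inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q_1,\ldots,Q_\ell$ be polynomials in $k$ variables over a real closed
field, with degrees bounded by $d_1\le\cdots\le d_\ell$, and suppose that the
real variety $V_i$ cut out by the first $i$ of them has real dimension at most
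$k_i$, where $k=k_0\ge k_1\ge\cdots\ge k_\ell$. We give a short proof, by
counting linearly independent polynomials, that $V_\ell$ has at most
\[
(2d_\ell-1)^{k_{\ell-1}}\prod_{1\le i<\ell}(2d_i-1)^{k_{i-1}-k_i}
\]
semi-algebraically connected components. This contains the real Bezout
inequality of Barone and Basu. It replaces their factor $O(k)^{2k}$ by $2^k$ and
requires no gaps between the degrees. Two supplementary arguments give their
bound for sign conditions, and extend the inequality above to the sum of all
Betti numbers of $V_\ell$, as they conjectured.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and motivation}
Throughout, $\R$ is a real closed field. By the work of Ole\u{\i}nik and
Petrovski\u{\i} \cite{OP}, Thom \cite{Thom} and Milnor \cite{Milnor}, the Betti
numbers of a variety in $\R^k$ given by equations of degree at most $d$ add up
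to at most $d(2d-1)^{k-1}$. This estimate is wasteful when some of the equations
have small degree. To describe what is known in that case we fix some notation.

\begin{notation}
We write $\Zer(Q_1,\ldots,Q_i)$ for the set of common zeros in $\R^k$ of
$Q_1,\ldots,Q_i$. For a semi-algebraic set $S$, we write $\dim S$ for its real
dimension and $b_0(S)$ for the number of its semi-algebraically connected
components, which we simply call components. If $\mathcal P$ is a finite set of
polynomials and $\sigma\in\{0,1,-1\}^{\mathcal P}$, then $\Reali(\sigma,S)$ is
the subset of $S$ on which each $P\in\mathcal P$ has sign $\sigma(P)$.
\end{notation}

\begin{notation}\label{not:main}
Fix integers $1\le d_1\le\cdots\le d_\ell$ and
$k=k_0\ge k_1\ge\cdots\ge k_\ell\ge0$. Let
$Q_1,\ldots,Q_\ell\in\R[X_1,\ldots,X_k]$, put $V_0=\R^k$ and
$V_i=\Zer(Q_1,\ldots,Q_i)$, and assume that $\deg Q_i\le d_i$ and
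$\dim V_i\le k_i$. Finally, put
\[
e_i=2d_i-1,\qquad
D=d_\ell^{k_{\ell-1}}\prod_{1\le i<\ell}d_i^{k_{i-1}-k_i}.
\]
\end{notation}

Barone and Basu treated two different degrees in \cite{BB12}, and then proved
the following general result.

\begin{theorem}[{\cite[Theorem 4]{BB16}}]\label{thm:BB}
Suppose that $d_1\ge2$ and that $d_{i+1}\ge(k+1)d_i$ for $2\le i<\ell$. Then
\begin{equation}\label{eq:BB}
b_0(V_\ell)\le O(1)^k\sum_\tau F(k,\tau)\,d_\ell^{\tau_{\ell-1}}
\prod_{1\le i<\ell}\bigl((k-\tau_{i-1}+1)d_i\bigr)^{\tau_{i-1}-\tau_i}.
\end{equation}
Here $\tau$ runs over the integer sequences
$k=\tau_0\ge\cdots\ge\tau_{\ell-1}\ge0$ with $\tau_i\le k_i$, and
\[
F(k,\tau)=(k-\tau_{\ell-1}+1)
\binom{k-\tau_{\ell-1}}{\tau_0-\tau_1,\ldots,\tau_{\ell-2}-\tau_{\ell-1}}.
\]
In particular, $b_0(V_\ell)\le O(1)^\ell O(k)^{2k}D$.
\end{theorem}

Their proof is the only one we know of. It approximates $V_\ell$ by pieces of
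non-singular complete intersections, with one family for each possible sequence
of local dimensions. These are built from iterated polar varieties in generic
coordinates, over a field with $3\ell$ infinitesimals. Their components are then
counted by Smith's inequality and the formula for the Betti numbers of a complex
complete intersection.

Barone and Basu conjectured that their bounds hold for the sum of all Betti
numbers, and Basu and Rizzie \cite{BR} obtained such an extension for two
degrees. Related bounds in terms of the degree of a complex variety are due to
Walsh \cite{Walsh} and to Basu and Parida \cite{BP}.

\subsection{Applications in discrete geometry}
Increasing sequences of degrees arise when the polynomial partitioning method of
Guth and Katz \cite{GK} is iterated, each new polynomial serving to partition
the points that lie on the zero set of the previous ones. See
\cite{BS,MP,Walsh} for the role of bounds of this type in incidence geometry and
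in range searching.

\subsection{Failure of the classical Bezout inequality over the reals}
The product of the degrees does not bound the number of isolated real solutions,
and the intermediate dimensions $k_i$ cannot be ignored.

\begin{example}[\cite{BB16}, after \cite{Fulton}]\label{ex:grid}
Let the $d_i$ be even and $k_\ell=0$. Split the variables into blocks of sizes
$k_{i-1}-k_i$, and let $Q_i$ be the sum of $\prod_{h=1}^{d_i/2}(X_j-h)^2$ over
the variables $X_j$ of the $i$-th block. Then $\dim V_i=k_i$, and $V_\ell$ is a
grid of $2^{-k}D$ points.
\end{example}

\subsection{Main results}
Our purpose is to give a short proof of the following form of
Theorem~\ref{thm:BB}. Its only hypotheses are those of Notation~\ref{not:main}.

\begin{theorem}\label{thm:main}
We have
\[
b_0(V_\ell)\le e_\ell^{k_{\ell-1}}\prod_{1\le i<\ell}e_i^{k_{i-1}-k_i}\le 2^kD.
\]
\end{theorem}

\begin{remark}
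The single summand of \eqref{eq:BB} with $\tau=(k_0,\ldots,k_{\ell-1})$ is at
least $D$. So Theorem~\ref{thm:main} implies both bounds of
Theorem~\ref{thm:BB}. By Example~\ref{ex:grid}, it is sharp up to a factor
$4^k$ when the degrees are even.
\end{remark}

The method gives two further results, neither of which is needed for
Theorem~\ref{thm:main}. The first implies \cite[Theorem 5]{BB16}, again by
comparison with a single summand.

\begin{theorem}\label{thm:signs}
Let $\mathcal P\subset\R[X_1,\ldots,X_k]$ consist of $s$ polynomials of degree
at most $d$, where $d\ge d_\ell$. Then
\[
\sum_{\sigma\in\{0,1,-1\}^{\mathcal P}}b_0(\Reali(\sigma,V_\ell))\le
\Bigl(\sum_{j=0}^{k_\ell}4^j\binom sj\Bigr)
(2d-1)^{k_\ell}\prod_{1\le i\le\ell}e_i^{k_{i-1}-k_i}.
\]
\end{theorem}

The second proves the conjecture of Barone and Basu in the case of varieties.

\begin{theorem}\label{thm:betti}
The bound of Theorem~\ref{thm:main} holds for the sum of the Betti numbers of
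$V_\ell$, with coefficients in any field.
\end{theorem}

\subsection{Outline of the proof of the main theorem}
We attach to a variety $V$ the set $N(V)$ of pairs $(x,\nabla g(x))$, where $g$
is a polynomial with a local minimum on $V$ at $x$. We count polynomial
functions on $N(V)$, giving weight $1/e$ to the point and weight $1$ to the
gradient. The growth rate of this count is a number $\rdeg_e V$, which equals
$e^k$ for $V=\R^k$. It has three properties.
\begin{enumerate}
\item Adding an equation of degree at most $(e+1)/2$ does not increase it.
\item Raising $e$ to $e'$ multiplies it by at most $(e'/e)^{\dim V}$.
\item It is at least $b_0(V)$.
\end{enumerate}
Theorem~\ref{thm:main} follows by applying (1) and (2) alternately, and then
(3). Singular and unbounded varieties need no separate treatment. The proof uses
no infinitesimals, no general position, and no form of Bezout's theorem.

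Several ingredients are borrowed. Barone and Basu \cite{BB16} raised the idea of
a ``real degree'' that controls intersections with hypersurfaces of large
degree. Up to sign, $N(V)$ is the set of proximal normals of variational
analysis \cite{RW}. Property (1) rests on the penalty method, as in McShane's
proof of the Lagrange multiplier rule \cite{McShane}. The limit of sheared sets
that occurs there is an elementary relative of the limit formulas for
characteristic cycles in \cite{Ginsburg,SV}. Property (2) uses Macaulay's method
of standard monomials \cite[Chapter 9]{CLO}. In (3), finding a point on each
component by minimizing a distance goes back to Seidenberg \cite{Seidenberg},
and counting by linear independence is in the spirit of \cite{RBG}. What we add
is the weighted count on $N(V)$ and the fact that it has these three properties.

Section~\ref{sec:prelim} contains the monomial count behind (2). The proof of
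Theorem~\ref{thm:main} is completed in
Sections~\ref{sec:rdeg}--\ref{sec:mainproof}. Theorems~\ref{thm:signs}
and~\ref{thm:betti} are proved after that.

\section{Preliminary results}\label{sec:prelim}

\subsection{Semi-algebraic sets}
For Theorem~\ref{thm:main} we need only three basic facts, valid over every real
closed field \cite[Sections 2.4, 2.5 and 2.8]{BCR}.
\begin{itemize}
\item A semi-algebraic set has finitely many components. They are
semi-algebraic, and are open and closed in it.
\item A continuous semi-algebraic function attains its minimum on every
non-empty, closed and bounded semi-algebraic set.
\item On a semi-algebraic set of real dimension at most $m$, any $m+1$
coordinates satisfy a non-zero polynomial relation.
\end{itemize}

\subsection{Weighted Hilbert functions}
\begin{notation}
Let $X=(X_1,\ldots,X_k)$ and $Y=(Y_1,\ldots,Y_k)$, and let $e\ge1$ be an
integer. The \emph{$e$-weight} of a monomial $X^\alpha Y^\beta$ is
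$|\alpha|/e+|\beta|$. Let $L_e(n)$ be the span of the monomials of $e$-weight at
most $n$. For an ideal $I\subset\R[X,Y]$, let $h_e(I,n)$ be the dimension of the
image of $L_e(n)$ in $\R[X,Y]/I$, and put
\[
\deg_e I=\limsup_{n\to\infty}\frac{k!\,h_e(I,n)}{n^k}\in[0,\infty].
\]
\end{notation}

For example, if $I=(Y_1,\ldots,Y_k)$, then $h_e(I,n)=\binom{en+k}{k}$ and
$\deg_e I=e^k$.

\begin{lemma}\label{lem:weights}
Suppose that for any $m+1$ of the variables $X_1,\ldots,X_k$, the ideal $I$
contains a non-zero polynomial in those variables alone. Then for $e'\ge e$,
\[
\deg_{e'}I\le(e'/e)^m\deg_e I.
\]
\end{lemma}

\begin{proof}
Order the monomials by $e'$-weight, breaking ties lexicographically. Call a
monomial \emph{standard} if it is not the leading monomial of a non-zero element
of $I$. Divisors of standard monomials are standard. Modulo $I$, the standard
monomials are linearly independent, and every other monomial is a combination of
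smaller ones. So $L_{e'}(n)$ contains exactly $h_{e'}(I,n)$ standard monomials,
and $L_e(n)$ contains at most $h_e(I,n)$.

Choose one polynomial as in the hypothesis for each set of $m+1$ variables, and
let the integer $c\ge1$ bound their degrees. A standard monomial
$X^\alpha Y^\beta$ is not divisible by any of their leading monomials, so at
most $m$ of its exponents $\alpha_i$ are $\ge c$.

We now shrink these large exponents by the factor $\lambda=e'/e$. Represent
$X^\alpha Y^\beta$ by the unit cube $(\alpha,\beta)+[0,1)^{2k}$ in
$\mathbb R^{2k}$, and apply to each of the first $k$ coordinates the injective
map
\[
a\longmapsto\min\bigl(a,\;c+(a-c)/\lambda\bigr).
\]
The cube of a standard monomial $X^\alpha Y^\beta\in L_{e'}(n)$ goes to a box of
volume at least $\lambda^{-m}$. This box is covered by cubes of monomials
$X^{\alpha'}Y^\beta$ with $\alpha_i'\le\min(\alpha_i,\,c+\alpha_i/\lambda)$ for
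all $i$. Such monomials are standard and belong to $L_e(n+kc)$. The boxes are
disjoint, so comparing volumes gives
\[
\lambda^{-m}h_{e'}(I,n)\le h_e(I,n+kc).
\]
Multiply by $k!/n^k$ and let $n\to\infty$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Definition and main properties of the real degree}\label{sec:rdeg}

\begin{definition}
For a closed semi-algebraic set $V\subset\R^k$, let
\[
N(V)=\{(x,\nabla g(x))\mid x\in V,\ g\in\R[X],\
g|_V\text{ has a local minimum at }x\}.
\]
The minimum need not be strict. If $I\subset\R[X,Y]$ is the ideal of all
polynomials vanishing on $N(V)$, we put
\[
H_e(V,n)=h_e(I,n),\qquad \rdeg_eV=\deg_eI.
\]
Thus $H_e(V,n)$ is the largest number of elements of $L_e(n)$ that are linearly
independent as functions on $N(V)$.
\end{definition}

Since $N(\R^k)=\R^k\times\{0\}$, we have
\begin{equation}\label{eq:start}
\rdeg_e\R^k=e^k.
\end{equation}
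Since $N(V)\subset V\times\R^k$, Lemma~\ref{lem:weights} gives
\begin{equation}\label{eq:scale}
\rdeg_{e'}V\le(e'/e)^m\rdeg_eV\qquad\text{if }\dim V\le m\text{ and }e'\ge e.
\end{equation}

\begin{proposition}\label{prop:cut}
Let $W=V\cap\Zer(Q)$, where $2\deg Q-1\le e$. Then $H_e(W,n)\le H_e(V,n)$ for
all $n$. In particular, $\rdeg_eW\le\rdeg_eV$.
\end{proposition}

\begin{proof}
We first claim that, given a neighborhood of a point $(x,\nabla g(x))$ of
$N(W)$, for every large enough $t\in\R$ this neighborhood contains a point
$(x',\xi')$ with
\begin{equation}\label{eq:shear}
\bigl(x',\,\xi'+t\nabla(Q^2)(x')\bigr)\in N(V).
\end{equation}
Replace $g$ by $g-g(x)+\|X-x\|^2$, which has the same gradient at $x$. Then
$g(x)=0$, and $g>0$ on $W\cap\partial B$ for every small enough closed ball $B$
centered at $x$. On the closed and bounded set
$\{u\in V\cap\partial B\mid g(u)\le0\}$ the polynomial $Q$ has no zero, so
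$g/Q^2$ is bounded there. Hence $g+tQ^2>0$ on $V\cap\partial B$ for all large
$t$. As $g+tQ^2$ vanishes at $x$, its minimum on $V\cap B$ is attained at a
point $x'$ interior to $B$. Then \eqref{eq:shear} holds with
$\xi'=\nabla g(x')$, and taking $B$ small proves the claim.

Now let $F_1,\ldots,F_h\in L_e(n)$ be linearly independent on $N(W)$. Choose
$z_1,\ldots,z_h\in N(W)$ with $\det(F_i(z_j))\neq0$. By the claim and
continuity, we can move the $z_j$ to points satisfying \eqref{eq:shear}, with a
common $t$, while keeping the determinant non-zero. Therefore the polynomials
\[
F_i\bigl(X,\,Y-t\nabla(Q^2)(X)\bigr),\qquad 1\le i\le h,
\]
are linearly independent on $N(V)$. They belong to $L_e(n)$, because the entries
of $\nabla(Q^2)$ have degree at most $e$ and so lie in $L_e(1)$.
\end{proof}

\subsection{Bound on the number of connected components}

\begin{proposition}\label{prop:components}
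For every closed semi-algebraic set $V\subset\R^k$ and every $e\ge1$, we have
$b_0(V)\le\rdeg_eV$.
\end{proposition}

\begin{proof}
Let $C_1,\ldots,C_b$ be the components of $V$. The polynomials of degree at most
$n$ form a space of functions on $\R^k$ of dimension $M=\binom{n+k}{k}$. So there
are points $y_1,\ldots,y_M\in\R^k$ and polynomials $p_1,\ldots,p_M$ of degree at
most $n$ with $p_i(y_{i'})=\delta_{ii'}$.

Let $x_{ij}$ be a point of $C_j$ nearest to $y_i$. As $C_j$ is open in $V$, the
polynomial $\frac12\|X-y_i\|^2$ has a local minimum on $V$ at $x_{ij}$, so
\[
z_{ij}=(x_{ij},\,x_{ij}-y_i)\in N(V).
\]
For each $i$ the points $x_{i1},\ldots,x_{ib}$ are distinct, so there are
products $q_{ij}$ of $b-1$ affine functions with
$q_{ij}(x_{ij'})=\delta_{jj'}$. The polynomial $p_i(X-Y)\,q_{ij}(X)$ belongs to
$L_e(n+b)$, equals $1$ at $z_{ij}$, and vanishes at all the other points
$z_{i'j'}$. Hence $H_e(V,n+b)\ge b\binom{n+k}{k}$ for all $n$, and the
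proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:mainproof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition~\ref{prop:cut} and \eqref{eq:start},
$\rdeg_{e_1}V_1\le e_1^k$. By Proposition~\ref{prop:cut} and \eqref{eq:scale},
for $1\le i<\ell$,
\[
\rdeg_{e_{i+1}}V_{i+1}\le\rdeg_{e_{i+1}}V_i
\le(e_{i+1}/e_i)^{k_i}\rdeg_{e_i}V_i.
\]
Together with Proposition~\ref{prop:components}, this gives
\begin{equation}\label{eq:chain}
b_0(V_\ell)\le\rdeg_{e_\ell}V_\ell
\le e_1^k\prod_{1\le i<\ell}(e_{i+1}/e_i)^{k_i}
=e_\ell^{k_{\ell-1}}\prod_{1\le i<\ell}e_i^{k_{i-1}-k_i}.
\end{equation}
The exponents on the right are non-negative and add up to $k$, so this is at
most $2^kD$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:signs}}
We use the standard device of replacing each polynomial by four nearby level
sets, as in \cite{BPR05,BB16}.

\begin{proof}[Proof of Theorem \ref{thm:signs}]
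Write $V=V_\ell$, $e=2d-1$, $\mathcal P=\{P_1,\ldots,P_s\}$ and
$A=\sum_{j=0}^{k_\ell}4^j\binom sj$. Pick a point in each of the components to
be counted. Let $\delta_i>0$ be smaller than every non-zero value of $|P_i|$ at
these points. For $\eps=(\eps_1,\ldots,\eps_s)$ with $0\le\eps_i<\delta_i$,
consider the closed set
\[
T_\eps=\{x\in V\mid \text{for each $i$, either }|P_i(x)|\le\eps_i
\text{ or }|P_i(x)|\ge\delta_i\}.
\]
The signs of the $P_i$ are locally constant on $T_0$, so the chosen points lie
in distinct components of $T_0$. By Proposition~\ref{prop:components},
\eqref{eq:scale} and \eqref{eq:chain}, it suffices to find, for each $n$, some
$\eps$ with
\begin{equation}\label{eq:signs}
H_e(T_0,n)\le H_e(T_\eps,n)\le A\,H_e(V,n).
\end{equation}

The first inequality holds for all small $\eps$. Indeed, let
$(x,\nabla g(x))\in N(T_0)$. As in Proposition~\ref{prop:cut}, we may assume
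that $g(x)=0$ and that $g>0$ on $T_0\cap\partial B$, where $B$ is a small closed
ball centered at $x$. The function $\max_i\min(|P_i|,\delta_i-|P_i|)$ is
positive on $V\setminus T_0$, so it has a positive lower bound on
$\{u\in V\cap\partial B\mid g(u)\le0\}$. On $T_\eps$ it is at most
$\max_i\eps_i$. Hence for small $\eps$ we have $g>0$ on $T_\eps\cap\partial B$,
and $g|_{T_\eps}$ has a local minimum inside $B$. Thus each point of $N(T_0)$ is
approximated by points of $N(T_\eps)$, and the determinant argument of
Proposition~\ref{prop:cut} applies.

For the second inequality, note that for all but finitely many $a$ the equation
$P_i^2=a^2$ lowers the dimension of a given non-empty variety. Choosing the
numbers one at a time, we can therefore fix the $\delta_i$, and then find
arbitrarily small $\eps_i>0$, so that no point of $V$ satisfies more than
$k_\ell$ of the equations $P_i=\pm\delta_i$, $P_i=\pm\eps_i$. For
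$x\in T_\eps$, let $W\subset V$ be cut out by those of these equations that hold
at $x$. Near $x$ we have $W\subset T_\eps$, so a local minimum on $T_\eps$ at
$x$ is also one on $W$. Hence $N(T_\eps)$ is covered by at most $A$ sets $N(W)$.
Each of them satisfies $H_e(W,n)\le H_e(V,n)$ by repeated use of
Proposition~\ref{prop:cut}, and \eqref{eq:signs} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:betti}}
Here all critical points must be counted, not only minima, and several of them
may merge as the penalty grows. To keep track of multiplicities we replace the
sets $N(V_i)$ by ideals. In this subsection we also use the Morse inequalities
\cite{Morse} and standard tools of semi-algebraic geometry \cite{BPRbook,BCR}:
triangulation, Hardt triviality, Sard's theorem, Puiseux series and the
Tarski--Seidenberg principle.

\begin{proof}[Proof of Theorem \ref{thm:betti}]
By Hardt triviality over the space of coefficients, and the invariance of
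dimension and homology under extension of real closed fields, we may assume that
$\R$ is the field of real algebraic numbers. Let $V\subset\mathbb R^k$ be the
extension of $V_\ell$, and let $b$ be the sum of its Betti numbers. We may
assume $b\ge1$.

\smallskip\noindent\emph{Critical points.}
Fix $y\in\mathbb R^k$ with coordinates algebraically independent over $\R$, and
put
\[
\Phi_t=\tfrac12\|X-y\|^2+\sum_{j=1}^\ell t_jQ_j^2 .
\]
Let $B$ be the ball $\frac12\|X-y\|^2\le\rho$, with $\rho\in\mathbb R$ so large
that $V\cap B$ is a deformation retract of $V$. The compact semi-algebraic set
$V\cap B$ is a retract of an open neighborhood $U\subset\mathbb R^k$. By
compactness of $B\setminus U$, there is $t_0>0$ such that
$V\cap B\subset\{\Phi_t\le\rho\}\subset U$ whenever all $t_j\ge t_0$. The Betti
numbers of $\{\Phi_t\le\rho\}$ then add up to at least $b$. So by the Morse
inequalities, if all $t_j\ge t_0$ and the critical points of $\Phi_t$ are
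non-degenerate, then at least $b$ of them satisfy $\Phi_t\le\rho$.

This last statement is first-order. It therefore holds over the field of
iterated algebraic Puiseux series
$K=\mathbb R\langle\eps_\ell\rangle\cdots\langle\eps_1\rangle$, in which
$0<\eps_1\ll\cdots\ll\eps_\ell\ll1$. Take $t_j=1/\eps_j$. The critical values of
the map $X+\sum_jt_j\nabla(Q_j^2)$ satisfy a non-zero polynomial equation over
$\R(t_1,\ldots,t_\ell)$, and $y$ satisfies none. So the critical points of
$\Phi_t$ are non-degenerate, and we obtain a set $S\subset K^k$ of $b$ critical
points with $\Phi_t\le\rho$.

\smallskip\noindent\emph{The ideals.}
Let $K_i=\mathbb R\langle\eps_\ell\rangle\cdots\langle\eps_{i+1}\rangle$, so
that $K_0=K$ and $K_\ell=\mathbb R$. Let $\OO_i\subset K$ be the local ring of
elements bounded over $K_i$, and $\mm_i$ its maximal ideal. Then
$\OO_i/\mm_i=K_i$ and $\mm_{i-1}\subset\mm_i$. Also $\eps_j\in\mm_i$ for
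$j\le i$, and $t_j\in\OO_i$ for $j>i$. The points of $S$ have coordinates in
$\OO_\ell\subset\OO_i$.

Let $x$ be the tuple of coordinate functions on $S$. Write $\OO_i[x]$ and
$\mm_i[x]$ for the sets of functions $S\to K$ given by polynomials with
coefficients in $\OO_i$ and in $\mm_i$, respectively. Since $\nabla\Phi_t=0$ on
$S$, the tuple
\[
\xi_i:=-\sum_{j\le i}t_j\nabla(Q_j^2)(x)=x-y+\sum_{j>i}t_j\nabla(Q_j^2)(x)
\]
has entries in $\OO_i[x]$. Hence
\[
I_i=\{F\in\R[X,Y]\mid F(x,\xi_i)\in\mm_i[x]\}
\]
is an ideal, for $0\le i\le\ell$. As $\xi_0=0$, we have $\deg_eI_0\le e^k$. The
theorem follows from the computation in Section~\ref{sec:mainproof} once we
verify three statements.

\smallskip\noindent
(1) \emph{For $1\le i\le\ell$ and $e=e_i$, we have
$h_e(I_i,n)\le h_e(I_{i-1},n)$.}
Let $F_1,\ldots,F_h\in L_e(n)$ with $h>h_e(I_{i-1},n)$. The polynomials
$F_a(X,Y-t_i\nabla(Q_i^2))$ lie in $L_e(n)\otimes\R(\eps_i)$, so they are
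linearly dependent modulo $I_{i-1}\otimes\R(\eps_i)$. Scale the coefficients
$c_a$ of a dependence so that they lie in $\R[\eps_i]$ and their constant terms
$c_a(0)$ are not all zero. Since $\R(\eps_i)\subset\OO_{i-1}$, substituting
$(x,\xi_{i-1})$ gives
\[
\sum_ac_aF_a(x,\xi_i)\in\mm_{i-1}[x]\subset\mm_i[x].
\]
As $\eps_i\in\mm_i$, we get $\sum_ac_a(0)F_a\in I_i$.

\smallskip\noindent
(2) \emph{Lemma~\ref{lem:weights} applies to $I_i$ with $m=k_i$.}
Let $f\in\R[X]$ vanish on $V_i$. Each $u\in S$ satisfies
$Q_j(u)^2\le\rho\eps_j$, so it reduces modulo $\mm_i$ to a point of the
extension of $V_i$ to $K_i$. Thus $f(u)\in\mm_i$. Expanding the identity
$\prod_{u\in S}(f(x)-f(u))=0$ shows that $f^b\in I_i$. Now take for $f$ a
non-zero relation among any $k_i+1$ coordinates on $V_i$.

\smallskip\noindent
(3) \emph{For every $e\ge1$, we have $\deg_eI_\ell\ge b$.}
Each coordinate function on $S$ satisfies a monic equation over $\OO_\ell$, so
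$\OO_\ell[x]$ is a finitely generated $\OO_\ell$-module. Choose monomials
$\mu_1,\ldots,\mu_r$ in $X$ that give a basis of $\OO_\ell[x]/\mm_\ell[x]$ over
$\mathbb R$. By Nakayama's lemma they generate $\OO_\ell[x]$. Hence they span
over $K$ the space $K[x]$ of all functions on $S$, and $r\ge b$.

Suppose that $\sum_ap_a(X-Y)\mu_a(X)\in I_\ell$, where the $p_a$ are polynomials
over $\R$. Since $x-\xi_\ell=y$, this means that
$\sum_ap_a(y)\mu_a(x)\in\mm_\ell[x]$. So every $p_a(y)$ is zero, and every $p_a$
is zero by the choice of $y$. With $c=\max_a\deg\mu_a$, it follows that
$h_e(I_\ell,n+c)\ge b\binom{n+k}{k}$ for all $n$, which proves (3).
\end{proof}

\end{document}
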